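\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Fields whose strong $u$-invariant is not a power of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even $n\geq 6$ we construct a field whose finite extensions all have $u$-invariant $n$ and whose function fields in one variable all have $u$-invariant $2n$. Thus every even positive integer is a strong $u$-invariant, and the $u$-invariant of a rational function field can be finite without being a power of $2$. For $n\geq 8$ we prove more: over every finitely generated extension of transcendence degree $d$ of our field, the largest number of variables in an anisotropic system of $r$ quadratic forms is exactly $2^dnr$. The construction rests on an index reduction theorem for possibly singular intersections of quadrics.

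\medskip\noindent
\emph{Mathematics Subject Classification (MSC 2020):} 11E81; 11E04, 14L24, 16K20, 19L47.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic different from $2$. Its $u$-invariant $u(F)$ is the supremum of the dimensions of the anisotropic quadratic forms over $F$. Kaplansky conjectured that a finite $u$-invariant is always a power of $2$. Merkurjev disproved this in \cite{Merkurjev} by realizing every even positive integer. Izhboldin \cite{Izhboldin} then obtained the value $9$, and Vishik \cite{Vishik} the values $2^j+1$ with $j\geq 3$. Recently Karpenko \cite{Karpenko} has realized every positive integer not of the form $2^j-1$ or $2^j-3$.

These constructions control forms over $F$ itself, and give no upper bound for the $u$-invariant of the rational function field $F(x)$. The invariant that behaves well under field extensions is the \emph{strong $u$-invariant} $u_s(F)$, introduced by Harbater, Hartmann and Krashen in \cite{HHK}. It is the least real number $n$ such that $u(K)\leq n$ for all finite extensions $K/F$ and $u(E)\leq 2n$ for all function fields $E/F$ in one variable. The values obtained from Tsen--Lang theory \cite{Lang}, from patching over such fields \cite{HHK}, and for $p$-adic fields \cite{PS,Leep13} are powers of $2$. We know of no earlier example in which $u_s(F)$ or $u(F(x))$ is finite and not a power of $2$. So Kaplansky's question arises again for function fields.

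A form over $F(x)$ unfolds into a system of arbitrarily many quadratic forms over $F$. To bound $u(F(x))$ by this route one needs a bound, linear in $r$, on the number of variables of an anisotropic system of $r$ forms. Leep's general bound \cite{Leep84} is $\frac12r(r+1)u(F)$. Moreover, $u(F)$ does not determine the answer. It can grow under finite extensions \cite{LM}, and Colliot-Th\'el\`ene and Madore \cite{CTM} found a field of cohomological dimension $1$ with an anisotropic pair of forms in five variables.

In this article we show that every even positive integer is a strong $u$-invariant (Corollary \ref{cor:strong}). For even $n\geq 8$ we obtain fields satisfying the exact analogue of the Tsen--Lang theorem for quadratic forms, with $n$ in place of a power of $2$ (Theorem \ref{thm:systems}). In particular, these fields satisfy $u(F(x_1,\ldots,x_d))=2^dn$ for all $d$.

We follow the scheme by which Chapman, Dolphin and Laghribi force the total linkage of Pfister forms in \cite[\S5]{CDL}, and which goes back to \cite{Merkurjev}. A condition is imposed one equation at a time by passing to a function field. Each equation is first cut down, in \cite{CDL} to an anisotropic part, so that its function field cannot destroy a chosen witness. Our equations are systems of quadratic forms, we cut them down to semistable subsystems, and our witness is a division algebra, as in \cite{Merkurjev}. Minimizing a system before solving it is familiar from the $p$-adic theory (see \cite{HB}).

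The main new step is to show that the witness survives (Theorem \ref{thm:index}). For one quadric this follows from Merkurjev's index reduction theorem, which he derived from Swan's computation of the $K$-theory of a quadric. Our varieties can be very singular. We work instead with Hilbert series, and use the topological $K$-theory of real projective spaces to find $2$-adic constraints on them.

\section{Preliminaries on systems of quadratic forms}

From now on all fields have characteristic $0$, and $\overline F$ denotes an algebraic closure of $F$. Our general references for quadratic forms are \cite{EKM} and \cite{Lam}.

A \emph{system over $F$} is a quadratic map $q:V\to W$ between nonzero finite-dimensional $F$-vector spaces. We always write $N=\dim V$ and $r=\dim W$, and we let $b$ be the symmetric bilinear map with $b(v,v)=q(v)$. A basis of $W$ identifies $q$ with an $r$-tuple of quadratic forms. We call $q$ \emph{isotropic} if $q(v)=0$ for some $v\neq 0$, and \emph{anisotropic} otherwise. Let $u_r(F)$ be the supremum of $N$ over the anisotropic systems with $\dim W=r$. Thus $u_1(F)=u(F)$.

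The next two lemmas are standard. The first is Lang's argument from \cite{Lang}.

\begin{lemma}\label{lemma:upper}
Suppose that $u_r(F)\leq cr$ for all $r$. If $E/F$ is finitely generated of transcendence degree $d$, then $u_r(E)\leq 2^dcr$ for all $r$.
\end{lemma}
\begin{proof}
It suffices to treat finite extensions and $E=F(x)$. If $[E:F]=e$, a system over $E$ is a system of $er$ forms in $eN$ variables over $F$, and the bound follows. If $E=F(x)$, we may assume that the coefficients are polynomials of degree at most $\delta_0$. Looking for a zero whose entries are polynomials of degree at most $\delta$ gives $r(2\delta+\delta_0+1)$ forms in $N(\delta+1)$ variables over $F$. If $N>2cr$, this system is isotropic for large $\delta$.
\end{proof}

\begin{lemma}\label{lemma:lower}
Let $F$ be a field.
\begin{enumerate}[$(a)$]
\item We have $u_r(F)\geq r\,u(F)$.
\item If $u(K)\geq n$ for all finite extensions $K/F$, then $u(E)\geq 2^dn$ for all finitely generated extensions $E/F$ of transcendence degree $d$.
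\item If a tensor product of $k\geq1$ quaternion $F$-algebras is a division algebra, then $u(F)\geq 2k+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $(a)$, take $r$ copies of an anisotropic form in disjoint sets of variables.

For $(b)$, a regular closed point on a model of $E$ gives a valuation on $E$ with value group $\ZZ^d$ and residue field finite over $F$. Now apply Springer's theorem on residue forms $d$ times.

For $(c)$, let $2l$ be the dimension of the anisotropic part of the sum of the norm forms of the $k$ algebras. This form lies in $I^2F$, so its Clifford algebra has index at most $2^{l-1}$. That algebra is Brauer equivalent to the given product, so $l\geq k+1$.
\end{proof}

Let $q$ be a system over $F$. Every $p\in W^*\otimes\overline F$ gives a quadratic form $q_p=p\circ q$ over $\overline F$. Let $\Sigma_R$ be the locally closed cone of nonzero $p$ such that $q_p$ has rank exactly $R$. For an integer $k\geq1$, we call $q$ \emph{$k$-large} if
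\begin{equation}\label{eq:large}
R\geq 4\dim\Sigma_R+2k-1\qquad\text{whenever }\Sigma_R\neq\emptyset\,.
\end{equation}
For $r=1$ this says that $q$ has rank at least $2k+3$. A system is $k$-large if and only if it is so after an arbitrary field extension. Applying \eqref{eq:large} to the dense stratum shows that $N>r$ for a $k$-large system.

\section{Large systems}

In this section we describe two sources of large systems.

We call $q$ \emph{semistable} if $0$ is not in the closure of its orbit under $\SL(V)\times\SL(W)$ over $\overline F$. By a theorem of Kempf \cite[\S4]{Kempf}, if a vector in a representation of a reductive group over a perfect field is not semistable, then it tends to $0$ under a one-parameter subgroup defined over that field.

We shall use this in coordinates. Let $(e_i)$ and $(f_l)$ be bases of $V$ and $W$, and let a one-parameter subgroup act on them with weights $v_i$ and $w_l$. Then it acts with weight $w_l-v_i-v_j$ on the coefficient of $f_l$ in $b(e_i,e_j)$.

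\begin{lemma}\label{lemma:cut}
Let $q$ be an anisotropic system over $F$. Then $q$ restricts to a semistable system $V'\to W'$ over $F$, with $V'\subseteq V$, $W'\subseteq W$ and $\dim V'/\dim W'\geq N/r$.
\end{lemma}
\begin{proof}
For a nonzero subspace $U\subseteq V$, let $\rho(U)\geq 1$ be the dimension of the span of $q(U)$. Choose $V'$ maximizing $\dim V'/\rho(V')$, and let $W'$ be the span of $q(V')$. After replacing $q$ by this restriction, we have
\[\rho(U)\geq (r/N)\dim U\qquad\text{for all subspaces }U\subseteq V\,.\]

Suppose that $q$ is not semistable. By Kempf's theorem there are bases over $F$ and integer weights with $\sum v_i=\sum w_l=0$, such that $f_l$ occurs in $b(e_i,e_j)$ only if $w_l\geq v_i+v_j+1$. For $s\in\RR$, take for $U$ the span of the $e_i$ with $v_i\geq s$. This gives
\[\#\{l\mid (w_l-1)/2\geq s\}\ \geq\ (r/N)\,\#\{i\mid v_i\geq s\}\,.\]
Integrating over $s\geq -c$, for large $c$, we obtain $rc-r/2\geq rc$, which is absurd.
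\end{proof}

\begin{lemma}\label{lemma:rank}
Let $q$ be semistable. If $\Sigma_R\neq\emptyset$, then $R\geq \frac{N}{2r}(\dim\Sigma_R+1)$.
\end{lemma}
\begin{proof}
We work over $\overline F$. Put $s=\dim\Sigma_R$, and let $p$ be a smooth point of an $s$-dimensional component of $\Sigma_R$. The tangent space at $p$ has dimension $s$ and contains $p$. Let $U$ be the radical of $q_p$, so that $\dim U=N-R$.

If $p'$ is a tangent vector, then $q_{p'}$ vanishes on $U$. Indeed, choose a formal arc $p(\tau)=p+\tau p'+\cdots$ in $\Sigma_R$. The rank is constant along it, so every $v\in U$ extends to an arc $v(\tau)$ in the radical of $q_{p(\tau)}$. The coefficient of $\tau$ in the identity $q_{p(\tau)}(v(\tau))=0$ is $q_{p'}(v)$.

Choose a basis of $W^*$ that starts with $p$ and whose first $s$ members span the tangent space, and let $(f_l)$ be the dual basis. Put $w_1=0$, $w_l=1$ for $2\leq l\leq s$, and $w_l=2$ for $l>s$. Choose a basis $(e_i)$ of $V$ containing a basis of $U$. Put $v_i=1$ if $e_i\in U$ and $v_i=0$ otherwise. Then $f_l$ occurs in $b(e_i,e_j)$ only if $w_l\geq v_i+v_j$.

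The averages of these weights are $\bar v=(N-R)/N$ and $\bar w=(2r-s-1)/r$. If $2\bar v>\bar w$, then the weights $Nr(v_i-\bar v)$ and $Nr(w_l-\bar w)$ define a one-parameter subgroup of $\SL(V)\times\SL(W)$ under which $q$ tends to $0$. Hence $2\bar v\leq\bar w$, which is the assertion.
\end{proof}

\begin{prop}\label{prop:semistable}
Let $k\geq 3$. Every anisotropic system over $F$ with $N>(2k+2)r$ restricts to a $k$-large system over $F$.
\end{prop}
\begin{proof}
By Lemma \ref{lemma:cut} we may assume that the system is semistable. Let $\Sigma_R\neq\emptyset$ and put $s=\dim\Sigma_R\geq1$. Lemma \ref{lemma:rank} gives
\[R\geq (k+1)(s+1)+1=4s+2k-1+(k-3)(s-1)\geq 4s+2k-1\,.\qedhere\]
\end{proof}

For $k=2$ this estimate is too weak. However, the systems that come from function fields in one variable satisfy a better one.

\begin{prop}\label{prop:curve}
Let $E/F$ be a function field in one variable, and let $\psi$ be an anisotropic quadratic form of dimension $13$ over $E$. Then there is an anisotropic $2$-large system over $F$.
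\end{prop}
\begin{proof}
Let $C$ be the smooth projective curve over $F$ with function field $E$, and write $\psi=\langle c_1,\ldots,c_{13}\rangle$. For a closed point $x\in C$, let $\varepsilon_x\in\{0,1\}$ be the parity shared by at least seven of the valuations $v_x(c_l)$. Define fractional ideals $\cL$ and $\cL_l$ on $C$ by
\[v_x(\cL)=\varepsilon_x\qquad\text{and}\qquad v_x(c_l)+2v_x(\cL_l)-\varepsilon_x\in\{0,1\}\,,\]
and put $\cV=\bigoplus_l\cL_l$. Then $\psi$ gives a quadratic map $\cV\to\cL$. At each point this map is diagonal, its entries are units or uniformizers, and at most six are uniformizers. Call a point \emph{bad} if a uniformizer occurs. There are only finitely many bad points.

Let $\cM$ be a high power of an ample line bundle, and consider the system
\[q:H^0(C,\cV\otimes\cM)\longrightarrow H^0(C,\cL\otimes\cM^2)\,.\]
It is anisotropic because $\psi$ is. To prove that it is $2$-large we pass to $\overline F$, which preserves the local description above. The system becomes a direct sum of systems indexed by the components of the curve. The condition $R\geq4\dim\Sigma_R+3$ is inherited by direct sums, since ranks and dimensions add. We may therefore assume that $C$ is connected. Put $\delta=\deg\cM$ and $\cN=\cL\otimes\cM^2$. The constants $c,c',c''$ below do not depend on $\delta$.

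Let $p$ be a nonzero functional on $H^0(\cN)$. Fix an integer $c>\frac12\deg\cL$ and a line bundle $\mathcal A$ of degree $\delta+c$. For large $\delta$, Riemann--Roch gives $h^0(\mathcal A)>h^0(\cN\otimes\mathcal A^{-1})$. Hence some nonzero $a\in H^0(\mathcal A)$ satisfies $p(a\cdot H^0(\cN\otimes\mathcal A^{-1}))=0$. Let $\Delta$ be an effective divisor of minimal degree $i$ such that $p$ vanishes on $H^0(\cN(-\Delta))$. We have just shown that $1\leq i\leq\delta+c$. Let $\beta\leq i$ be the number of distinct bad points in $\Delta$.

The functional $p$ is induced by a functional $\bar p$ on $H^0(\cN|_\Delta)$. By the minimality of $\Delta$, it is nonzero on the socle at each point of $\Delta$. Consider the quadratic form $\bar p\circ\psi$ on $H^0((\cV\otimes\cM)|_\Delta)$. At a point of multiplicity $\mu$, a unit entry contributes $\mu$ to its rank and a uniformizer contributes $\mu-1$. So its rank is at least $13i-6\beta$.

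The form $q_p$ is the pullback of this form along the restriction map, whose image has codimension at most $h=h^1((\cV\otimes\cM)(-\Delta))$. Therefore the rank $R$ of $q_p$ satisfies
\[R\geq 13i-6\beta-2h\geq 4(2i-\beta)+3+(3i-3-2h)\,.\]
By Riemann--Roch, $h=0$ if $i\leq\delta-c'$, and $h\leq c''$ for all $i\leq\delta+c$. For large $\delta$ it follows that $3i-3\geq 2h$ in all cases. Thus $R\geq4(2i-\beta)+3$.

Finally, the functionals with given $i$ and $\beta$ lie in a constructible set of dimension at most $2i-\beta$. Indeed, $\Delta$ depends on at most $i-\beta$ parameters, and $\bar p$ on $i$ parameters. This proves \eqref{eq:large} for $k=2$.
\end{proof}

\section{Function fields of large systems}

Fix $k,r\geq 1$ and put
\[a_j=k+2(r-j)\qquad(0\leq j<r)\,.\]
Let $J$ be the ideal of $\Lambda=\ZZ[t,t^{-1}]$ generated by $(1-t^2)^r$ and the elements
\[g_j=(1-t^2)^j(1-t)^{a_j}\qquad(0\leq j<r)\,.\]
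It is invariant under $t\mapsto t^{-1}$. We shall show that $J$ contains the numerator of the Hilbert series of every graded module on the zero locus of a $k$-large system. We begin with the arithmetic property of $J$ that we need.

\begin{lemma}\label{lemma:div}
Let $P\in J$ and $G=P/(1-t^2)^r$. Then $G$ has no pole at $t=1$, and $G(1)\in\ZZ$. If moreover $P\in 2^e\Lambda$ with $e\leq k$, then $2^e$ divides $G(1)$.
\end{lemma}
\begin{proof}
After multiplying $P$ by a power of $t$, we can write
\[G=f_0+\sum_{i=1}^r f_i\,\frac{(1-t)^{k+i}}{(1+t)^i}\qquad\text{with }f_i\in\ZZ[t]\,.\]
This gives the first assertion.

Put $s=1+t$, so that $G\in\ZZ[s,s^{-1}]$ and $t=1$ corresponds to $s=2$. If $P\in2^e\Lambda$, then $G\in2^e\ZZ[s,s^{-1}]$ by Gauss's lemma. So the terms of $G$ of nonnegative degree in $s$ contribute a multiple of $2^e$ to $G(1)$. The terms of negative degree all come from the summands $f_i\,(2-s)^{k+i}s^{-i}$. They are integer combinations of monomials $2^{k+i-l}s^{l+l'-i}$ with $l,l'\geq0$. At $s=2$ such a monomial equals $2^{k+l'}$, which is also a multiple of $2^e$.
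\end{proof}

Next we realize $J$ topologically. Consider the pairs $(y,p)$ of unit vectors
\[y=(y_1,\ldots,y_{a_0})\in\CC^{a_0},\qquad p=(p_0,\ldots,p_{r-1})\in\CC^r\,.\]
The \emph{index} of $p$ is the largest $j$ with $p_j\neq0$. Let $T$ be the set of pairs such that, with $j$ the index of $p$,
\[y_l=0\ \text{ for }l>a_j\qquad\text{and}\qquad y_{a_j}^2p_j\in\RR_{\geq0}\,.\]
Since the sequence $(a_j)$ is strictly decreasing, $T$ is closed, and hence compact. The circle $S^1$ acts freely on $T$ by $\lambda(y,p)=(\lambda y,\lambda^{-2}p)$. Let $B=T/S^1$. We identify $\Lambda$ with the representation ring of $S^1$. This gives a homomorphism from $\Lambda$ to the complex topological $K$-theory $K_{S^1}(T)=K^0(B)$.

\begin{lemma}\label{lemma:K}
The kernel of $\Lambda\to K^0(B)$ is contained in $J$.
\end{lemma}
\begin{proof}
For each $j$, the coordinates $y_1,\ldots,y_{a_j},p_0,\ldots,p_{j-1}$ have no common zero on $T$. They form a section of a vector bundle on $B$ whose Euler class is $g_j$ up to a unit. Hence $g_j$ lies in the kernel.

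Let $B_j\subseteq B$ be the closed subset on which $p$ has index at most $j$, and put $B_{-1}=\emptyset$. An orbit of index $j$ meets the slice $p_j>0$ in two points $(\pm y,p)$, and there $y\in\CC^{a_j-1}\times\RR$. Therefore
\[B_j\setminus B_{j-1}\simeq\CC^j\times\RR\PP^{2a_j-2}\,.\]
On this set $t$ is the class of the complexified tautological line bundle. Recall from \cite[(2.7.7)]{Atiyah} that
\[K^0(\RR\PP^{2a-2})=\Lambda/(1-t^2,(1-t)^a)\qquad\text{and}\qquad K^1(\RR\PP^{2a-2})=0\,.\]
By Bott periodicity and induction on $j$, we have $K^1(B_j)=0$, and the map
\[\Lambda/(1-t^2,(1-t)^{a_j})\simeq K^0(B_j,B_{j-1})\longrightarrow K^0(B_j)\]
is injective. The Bott generator on the left is pulled back from the pair $(\CC\PP^j,\CC\PP^{j-1})$ along $(y,p)\mapsto[p]$. Since $\mathcal O(1)$ pulls back to $t^{\pm2}$, the image of this generator is $(1-t^2)^j$ up to a unit. Consequently, if $f\in\Lambda$ and $(1-t^2)^jf$ vanishes on $B_j$, then $f\in(1-t^2,(1-t)^{a_j})$.

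Now let $P$ be in the kernel. Suppose that $P\equiv(1-t^2)^jf$ modulo $(g_0,\ldots,g_{j-1})$, which is trivially true for $j=0$. Then $(1-t^2)^jf$ vanishes on $B_j$. By the previous paragraph, $P$ is congruent to a multiple of $(1-t^2)^{j+1}$ modulo $(g_0,\ldots,g_j)$. After $r$ steps we obtain $P\in J$.
\end{proof}

\begin{lemma}\label{lemma:map}
Let $q:V\to W$ be a $k$-large system over $\CC$, and let $S^1$ act on $V$ by scalars. Then there is a continuous $S^1$-equivariant map $T\to V\setminus q^{-1}(0)$.
\end{lemma}
\begin{proof}
Identify $W^*$ with $\CC^r$ by a general basis. Then for all $R$ and $j$, the intersection of $\Sigma_R$ with the subspace $p_{j+1}=\cdots=p_{r-1}=0$ is empty or has dimension at most $\dim\Sigma_R-(r-1-j)$.

Fix a hermitian metric on $V$. Let $S_p$ be the real self-adjoint operator on $V$ associated with the real quadratic form $\mathrm{Re}\,q_p$, and let $S_p^+=\frac12(S_p+|S_p|)$ be its positive part. The map $p\mapsto S_p^+$ is continuous and semialgebraic, and it has the following properties.
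\begin{itemize}
\item The real rank of $S_p^+$ equals the complex rank of $q_p$.
\item We have $\mathrm{Re}\,q_p(v)>0$ for every nonzero $v$ in the image of $S_p^+$.
\item We have $S^+_{\lambda^{-2}p}=\lambda S_p^+\lambda^{-1}$ for $\lambda\in S^1$.
\end{itemize}
For $\alpha\in\Hom_\CC(\CC^{a_0},V)$, the map $\Phi_\alpha(y,p)=S_p^+(\alpha y)$ is therefore continuous and equivariant. It suffices to find $\alpha$ such that $\Phi_\alpha$ has no zero on $T$.

Let $T_{j,R}$ be the set of $(y,p)\in T$ such that $p\in\Sigma_R$, the index of $p$ is $j$, and $p_j>0$. Every orbit meets one of these finitely many semialgebraic sets. Put $s=\dim\Sigma_R$ and $i=r-j$. If $T_{j,R}\neq\emptyset$, then $i\leq s$, and by \eqref{eq:large}
\[\dim_\RR T_{j,R}\leq 2(s-i)+2a_j-2=2s+2i+2k-2\leq 4s+2k-2<R\,.\]
For fixed $(y,p)\in T_{j,R}$, the maps $\alpha$ with $\Phi_\alpha(y,p)=0$ form a real linear subspace of codimension $R$, because $y\neq0$. The union of these subspaces over $T_{j,R}$ is thus a semialgebraic set of positive codimension. Any $\alpha$ outside all these unions is as required.
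\end{proof}

Let $q$ be a system over $F$. We write $A_q$ for the quotient of the polynomial ring $F[V]$ by the ideal generated by the $r$ components of $q$, and we put $X_q=\mathrm{Proj}\,A_q$. For a finitely generated graded $A_q$-module $M$, define $P_M\in\Lambda$ by
\[\sum_j(\dim_FM_j)\,t^j=\frac{P_M(t)}{(1-t)^N}\,.\]

\begin{prop}\label{prop:hilbert}
If $q$ is $k$-large, then $P_M\in J$ for every finitely generated graded $A_q$-module $M$.
\end{prop}
\begin{proof}
Both $q$ and $M$ are defined over a finitely generated subfield of $F$, which embeds in $\CC$. Hilbert series and $k$-largeness are unaffected by field extensions, so we may assume that $F=\CC$.

Choose a finite graded free resolution of $M$ over $\CC[V]$. It is a complex of $S^1$-equivariant vector bundles on $V$, exact outside $q^{-1}(0)$. The alternating sum of its terms is $P_M(t^{\pm1})$, the sign depending on conventions. Its pullback along the map of Lemma \ref{lemma:map} is exact everywhere on $T$. Hence this sum vanishes in $K^0(B)$, and Lemma \ref{lemma:K} applies.
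\end{proof}

\begin{theorem}\label{thm:index}
Let $q$ be a $k$-large system over $F$.
\begin{enumerate}[$(a)$]
\item The scheme $X_q$ is a geometrically integral complete intersection of codimension $r$ in $\PP(V)$.
\item Every central division $F$-algebra of degree dividing $2^k$ remains a division algebra over $F(X_q)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $(a)$ we may assume that $F$ is algebraically closed. Let $\mathfrak p$ be a minimal prime of $A_q$, of codimension $c\leq r$ in $F[V]$. Then $P_{A_q/\mathfrak p}=(1-t)^cf$, where $f(1)>0$ is the degree of the corresponding component. By Proposition \ref{prop:hilbert} and Lemma \ref{lemma:div}, we have $c=r$, and $2^r$ divides $f(1)$.

Thus $A_q$ is a complete intersection. Its degree is $2^r$, so it has only one minimal prime, and this has multiplicity $1$. A complete intersection has no embedded primes, so $A_q$ is a domain. Since $N>r$, the scheme $X_q$ is nonempty. This proves $(a)$.

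It follows that $P_{A_q}=(1-t^2)^r$. Hence the rank of a finitely generated graded $A_q$-module $M$ is the value of $P_M/(1-t^2)^r$ at $t=1$.

For $(b)$, let $D$ be a central division $F$-algebra of degree $2^e$ with $e\leq k$. Put $K=F(X_q)$ and $m=\ind(D_K)$. Choose a minimal left ideal $I$ of $D_K$, so that $\dim_KI=2^em$. A nonzero element $z\in A_q$ of degree $1$ gives an inclusion of graded rings $A_q\subseteq K[z]$. Put
\[M=\bigoplus_{j\geq0}\big(D\otimes_F(A_q)_j\big)\cap Iz^j\,.\]
This is a graded left ideal of $D\otimes_FA_q$. As an $A_q$-module it is finitely generated, and clearing denominators shows that its rank is $2^em$. Each $M_j$ is a left vector space over $D$, so $P_M\in2^{2e}\Lambda$.

Over $\overline F$ the algebra $D$ is split. By Morita equivalence, $M\otimes_F\overline F$ is a direct sum of $2^e$ copies of a graded module $M'$ over $A_q\otimes_F\overline F$. This module has rank $m$, and $P_{M'}\in2^e\Lambda$. By Proposition \ref{prop:hilbert} and Lemma \ref{lemma:div}, $2^e$ divides $m$. Hence $D_K$ is a division algebra.
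\end{proof}

For $r=1$, Theorem \ref{thm:index} recovers Merkurjev's result that a division algebra of degree at most $2^k$ stays division over the function field of a form of dimension at least $2k+3$ (see \cite[(30.9)]{EKM}), in the case of $2$-power degree.

\section{Fields with prescribed strong $u$-invariant}

We now address the following question.

\begin{question}\label{question}
If $u_s(F)$ or $u(F(x))$ is finite, must it be a power of $2$? For which $n$ is there a field with $u_r(F)=nr$ for all $r$?
\end{question}

One construction serves for both parts.

\begin{prop}\label{prop:tower}
Let $F_0$ be a field and $k\geq1$. There is a field extension $F/F_0$ with the following properties.
\begin{enumerate}[$(i)$]
\item Every $k$-large system over $F$ is isotropic.
\item We have $u(K)\geq2k+2$ for every finite extension $K/F$.
\end{enumerate}
\end{prop}
\begin{proof}
Call a field extension $L'/L$ \emph{harmless} if $D\otimes_LL'$ is a division algebra for every finite-dimensional division $L$-algebra $D$ whose degree over its centre divides $2^k$. Harmless extensions are closed under composition and directed unions, and purely transcendental extensions are harmless.

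If $q$ is a $k$-large system over $L$, then $L(X_q)/L$ is harmless. Indeed, let $Z$ be the centre of $D$. Then $Z\otimes_LL(X_q)=Z(X_q)$ by Theorem \ref{thm:index}, $(a)$, and part $(b)$ applies to the $k$-large system $q_Z$.

Let $\widehat L$ be the free compositum of the fields $L(X_q)$, where $q$ runs over all $k$-large systems $L^N\to L^r$. It is the directed union of the function fields of the finite products of the varieties $X_q$. As $k$-large systems remain $k$-large under field extension, $\widehat L/L$ is harmless. Every $k$-large system over $L$ is isotropic over $\widehat L$.

Starting from $F_0$, define inductively
\[L_i=F_i(x_{i1},y_{i1},\ldots,x_{ik},y_{ik})\qquad\text{and}\qquad F_{i+1}=\widehat{L_i}\,,\]
where the $x_{il}$ and $y_{il}$ are new indeterminates. Let $F=\bigcup_iF_i$. A $k$-large system over $F$ is defined and $k$-large over some $F_i$, and so it is isotropic over $F_{i+1}$. This proves $(i)$.

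Let $K/F$ be a finite extension. Then $K=K_i\otimes_{F_i}F$ for some $i$ and some finite extension $K_i/F_i$. Over the rational function field $K_i\otimes_{F_i}L_i$, the tensor product $D$ of the $k$ quaternion algebras $(x_{il},y_{il})$ is a division algebra of degree $2^k$. Since $F/L_i$ is harmless, $D\otimes_{L_i}F$ is a division algebra, and its centre is $K$. Now $(ii)$ follows from Lemma \ref{lemma:lower}, $(c)$.
\end{proof}

\begin{theorem}\label{thm:systems}
Let $n\geq8$ be even and let $F_0$ be a field of characteristic $0$. There is a field extension $F/F_0$ such that
\[u_r(E)=2^dnr\]
for all $r\geq1$ and all finitely generated extensions $E/F$ of transcendence degree $d\geq0$. In particular, $u(F(x_1,\ldots,x_d))=2^dn$.
\end{theorem}
\begin{proof}
Write $n=2k+2$, so that $k\geq3$, and take $F$ as in Proposition \ref{prop:tower}. By Proposition \ref{prop:semistable}, an anisotropic system over $F$ with $N>nr$ would restrict to an anisotropic $k$-large system. This contradicts $(i)$. Hence $u_r(F)\leq nr$ for all $r$, and Lemma \ref{lemma:upper} gives $u_r(E)\leq2^dnr$. The opposite inequality follows from $(ii)$ and Lemma \ref{lemma:lower}, $(a)$ and $(b)$.
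\end{proof}

\begin{theorem}\label{thm:six}
Let $F_0$ be a field of characteristic $0$. There is a field extension $F/F_0$ such that $u(K)=6$ for all finite extensions $K/F$ and $u(E)=12$ for all function fields $E/F$ in one variable.
\end{theorem}
\begin{proof}
Take $F$ as in Proposition \ref{prop:tower} with $k=2$. By $(i)$ and Proposition \ref{prop:curve} we have $u(E)\leq12$. By $(ii)$ and Lemma \ref{lemma:lower}, $(b)$ we have $u(E)\geq12$. For a finite extension $K/F$, property $(ii)$ and Springer's theorem give $12\leq2u(K)\leq u(K(x))=12$.
\end{proof}

\begin{cor}\label{cor:strong}
For every even positive integer $n$ there is a field $F$ with
\[u(F)=u_s(F)=n\qquad\text{and}\qquad u(F(x))=2n\,.\]
\end{cor}
\begin{proof}
For $n=2$ and $n=4$, take rational function fields over $\CC$ in one and two variables, and apply Lemmas \ref{lemma:upper} and \ref{lemma:lower} with $\CC$ as the ground field. For $n=6$ use Theorem \ref{thm:six}, and for $n\geq8$ use Theorem \ref{thm:systems}.
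\end{proof}

\begin{remark}
Corollary \ref{cor:strong} answers the first part of Question \ref{question} in the negative. For the second part, Theorem \ref{thm:systems} and the fields used for $n=2,4$ give every even value other than $6$. We have not settled the second part for $n=6$, where the estimate in Proposition \ref{prop:semistable} fails. Nor do we obtain odd values greater than $1$, or examples in positive characteristic. Our results do not decide whether the finiteness of $u(F)$ implies that of $u(F(x))$ for an arbitrary field $F$.
\end{remark}

\end{document}
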